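\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathbb W}
\newcommand{\G}{\mathbb G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\sG}{\mathsf G}
\newcommand{\sv}{\mathsf v}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hb}{\tfrac{\beta^2}{2}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Upd}{Update}
\DeclareMathOperator{\Refine}{Refine}
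\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Subexponential-Time Sampling and Counting for the\\ Sherrington--Kirkpatrick Model at Every Low Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Gibbs measure of the Sherrington--Kirkpatrick model on $N$ spins can be sampled, and its partition function approximated, in subexponential time throughout the spin-glass phase. Polynomial-time algorithms are known at inverse temperatures $\beta<1$. For $\beta>1$ stable algorithms fail, and the known running times are exponential in $N$. For every fixed $\beta>1$ and typical disorder, our algorithm runs in time $\exp(N^{1-c_*})$, where $c_*>0$ is an absolute constant. It returns a sample with total variation error $e^{-\sqrt N}$ and an estimate of the partition function with relative error $e^{-\sqrt N}$. The method applies the candidate-augmented importance sampling of Blanchet, Dupuis and Liu to the stochastic localization process. Its guide is the generalized TAP free energy, whose near-maximizers are followed through the Parisi tree and then along the localization path.
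\end{abstract}

\noindent\textbf{MSC2020 subject classifications.} Primary 65C05, 82B44; secondary 60K35, 68Q87.

\tableofcontents

\section{Introduction}

This paper concerns the cost of sampling from the Sherrington--Kirkpatrick (SK) model at low temperature. Let $A$ be an $N\times N$ GOE matrix, with variance $1/N$ off the diagonal and $2/N$ on it. For an inverse temperature $\beta$, put
\[
H(u)=\frac\beta2\,u\cdot Au,\qquad Z=\sum_{\sigma\in\{-1,1\}^N}e^{H(\sigma)},\qquad \mu(\sigma)=\frac{e^{H(\sigma)}}Z .
\]
Given $A$, we want to draw a sample from $\mu$ and to compute $Z$ up to a factor $1+o(1)$.

The model is a standard test case for average-case algorithms, and three tasks have received most of the attention.
\begin{itemize}
\item Optimization: a configuration with nearly maximal energy per spin can be found in polynomial time \cite{Mon,HCKO}.
\item Sampling: following \cite{EKZ,AMS}, polynomial-time sampling in total variation has been established for all $\beta<1$ \cite{LSS,OAIgap,DHMR,HLY}.
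\item Counting: the partition function can be approximated efficiently at high temperature, see for instance \cite{HLY}. Computing it exactly is hard on average \cite{GK}.
\end{itemize}

For $\beta>1$ the equilibrium theory is well developed. The free energy is given by the Parisi formula \cite{Gue,Tal}. Lopatto proved that the Parisi measure is supported on an interval \cite{Lop}, and Aronow and Lopatto obtained a polynomial rate of convergence for the free energy \cite{AL}. The results on sampling are mostly negative. El Alaoui, Montanari and Sellke ruled out all algorithms that are stable under perturbations of $A$ \cite{AMS}. Sellke proved that Glauber dynamics has exponential mixing time for large $\beta$ \cite{Sel}. The point $\beta=1$ is therefore believed to mark the onset of computational hardness \cite{LSS}. These works leave open whether sampling and counting in the spin-glass phase require exponential time. To our knowledge, no algorithm with running time $e^{o(N)}$ was known for either task at any $\beta>1$.

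Our main result answers this question. There is an absolute constant $c_*>0$ such that, for every fixed $\beta>1$ and with high probability over $A$, an algorithm with running time $\exp(N^{1-c_*})$ outputs $\bar\sigma$ and $\overline Z$ with
\[
\|\mathrm{Law}(\bar\sigma)-\mu\|_{\rm TV}\le e^{-\sqrt N},\qquad
\mathbb P\bigl\{|\overline Z/Z-1|>e^{-\sqrt N}\bigr\}\le e^{-\sqrt N}.
\]
This is Theorem~\ref{thm:main}.

The sampling mechanism comes from the work of Blanchet, Dupuis and Liu on Brownian motion among Poissonian obstacles \cite{BDL}. They cut a path into blocks, draw a subexponential cloud of candidates for each block, and select one candidate according to a guide. Because the average score of the cloud is kept in the weight, the output is properly weighted \cite{LC} for any positive guide. The second moment splits into a diagonal term, which the size of the cloud suppresses, and an off-diagonal term, which involves only the mean score. The guide therefore has to be correct only on the exponential scale. This matters here because spin-glass theory describes low-temperature partition functions only on that scale.

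We apply the mechanism to stochastic localization \cite{Eld,AMS}. The guide is the maximum of the generalized Thouless--Anderson--Palmer (TAP) free energy of Chen, Panchenko and Subag \cite{CPS}. Unlike the guide in \cite{BDL}, it has no closed form, and most of our work goes into computing it. We prove that the near-maximizers of the TAP functional form subexponentially many clusters, that each cluster can be searched in subexponential time, and that the relevant clusters are linked to the origin by short steps. The last property has two parts. One follows the Parisi tree down to a pure state, and the other follows the localization path inside that state.

The closest earlier result is \cite{OAIup}. It shows that Glauber dynamics at $\beta>1$, started from a typical configuration \emph{drawn from $\mu$}, comes within total variation distance $1/4$ of equilibrium in time $\exp(N^{1-c})$. It needs a Gibbs sample as input, so it does not by itself give a sampler or an estimate of $Z$. Our algorithm receives only $A$.

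Section~\ref{sec:model} introduces the model, the zero-variance law and the TAP functional. Section~\ref{sec:alg} gives the algorithm. Sections~\ref{sec:exact}--\ref{sec:eff} prove unbiasedness, a second-moment identity and the main theorem, and Section~\ref{sec:disc} lists open questions. The appendices contain the local search, the operation model and the interpolation estimates.

\section{The target measure and the ideal change of measure}\label{sec:model}

\subsection{The model and the Parisi measure}

Fix $\beta>1$ and take $N$ large. Constants $C,c>0$ depend only on $\beta$. Write $\Sigma=\{-1,1\}^N$, $\cC=[-1,1]^N$ and $\avg_i=N^{-1}\sum_i$. We use the normalized inner product $\ip uv=u\cdot v/N$ and its norm $\|u\|$, so that $\E H(u)H(v)=N\hb\ip uv^2$. A statement holds \emph{for typical $A$} if it holds with probability at least $1-e^{-c\sqrt N}$. We always include $\|A\|_{\rm op}\le3$ in this event.

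Let $\zeta$ be the distribution function of the Parisi measure, and let $\Phi$ solve
\begin{equation}\label{eq:pde}
\Phi_s+\hb\bigl(\Phi_{xx}+\zeta(s)\Phi_x^2\bigr)=0,\qquad\Phi(1,x)=\log2\cosh x .
\end{equation}
Thus $\zeta$ minimizes the Parisi functional, whose minimum is $\sP=\Phi(0,0)-\hb\int_0^1s\zeta(s)\dd s$. Put $\varphi=\Phi_x$ and
\[
\mathrm dX_s=\beta^2\zeta(s)\varphi(s,X_s)\dd s+\beta\dd W_s,\qquad X_0=0,\qquad \Gamma(s)=\E\varphi(s,X_s)^2 .
\]
We use the following known results. Parts (ii) and (iii) are from 2026 preprints.

\begin{proposition}[Parisi inputs]\label{prop:inputs}\leavevmode
\begin{enumerate}
\item[(i)] \emph{(\cite{AC1}; see \cite[Section 2]{Lop}.)} The function $\Phi(s,\cdot)$ is even, $|\Phi_x|\le1$, $0<\Phi_{xx}\le1$, and all higher $x$-derivatives are bounded. The process $\varphi(s,X_s)$ is a martingale. The derivative $\Gamma'(s)=\beta^2\E\Phi_{xx}(s,X_s)^2$ is continuous, and $\Gamma(s)=s$ on the support of the Parisi measure.
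\item[(ii)] \emph{(\cite[Theorem 1.1]{Lop}.)} The support is an interval $[0,q_*]$ with $0<q_*<1$. There is exactly one atom, and it is at $q_*$.
\item[(iii)] \emph{(\cite[Theorem 1.1]{AL}.)} $0\le\sP-N^{-1}\E\log Z\le CN^{-1/2}$.
\end{enumerate}
\end{proposition}

By (iii) and Gaussian concentration, for typical $A$,
\begin{equation}\label{eq:Z}
|N^{-1}\log Z-\sP|\le2N^{-1/4}.
\end{equation}
For $s\ge q_*$ we have $\Phi(s,x)=\log2\cosh x+\hb(1-s)$. We use this formula, with $\zeta=1$, to extend $X$ and $\Gamma$ to $s>1$.

\subsection{Continuation value and zero-variance benchmark}

For $y\in\R^N$ let $Z(y)=\sum_\sigma e^{H(\sigma)+y\cdot\sigma}$, and let $\mu_y$ be the corresponding Gibbs measure. Let $B$ be a standard Brownian motion in $\R^N$, and fix times $t_k=k\tau$ for $0\le k\le K$. We consider two laws.
\begin{itemize}
\item Under the base law $\W$, $y_k=B_{t_k}$.
\item Under the target law $\Q$, $\sigma\sim\mu$ is independent of $B$ and $y_k=t_k\sigma+B_{t_k}$.
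\end{itemize}
The density of $(y_0,\dots,y_k)$ under $\Q$ with respect to $\W$ is $h_k/Z$, where
\[
h_k=Z(y_k)e^{-Nt_k/2},\qquad h_0=Z .
\]
Given the whole path, $\sigma$ has law $\mu_{y_K}$ under $\Q$. Tilting each Gaussian step by $h_{k+1}/h_k$ would thus give an exact sampler and a zero-variance estimator of $Z$. The continuation values $h_k$ are partition functions themselves, so a substitute is needed.

\subsection{The TAP route and its obstruction}

For $a\in[-1,1]$ let $\Lambda(q,a)=\inf_x\{\Phi(q,x)-ax\}$. For $m\in\cC$ and $q=\|m\|^2$, define
\[
V(m)=\avg_i\Lambda(q,m_i)-\hb\int_q^1s\zeta(s)\dd s,\qquad F(m)=\frac{H(m)}N+V(m).
\]
This is the functional of \cite{CPS} with the order parameter fixed at $\zeta$, as in \cite{JSS}. Note that $F(0)=\sP$. Set
\[
F_y(m)=F(m)+\ip ym,\qquad g(y)=\max_{\cC}F_y,\qquad \cN(y,x)=\{m\in\cC:F_y(m)\ge g(y)-x\}.
\]
The functions $g(y)$ and $N^{-1}\log Z(y)$ are $1$-Lipschitz for $\|\cdot\|$. Moreover,
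\begin{equation}\label{eq:holder}
\cN(y,x)\subset\cN(y',x+2\|y-y'\|),\qquad |F(m)-F(m')|\le C\|m-m'\|^{1/2},
\end{equation}
where the second bound follows from Lemma~\ref{lem:scalar}(a) when $\|A\|_{\rm op}\le3$. We write $\G=\cC\cap N^{-1}\mathbb Z^N$.

We will see that $e^{Ng(y)}$ is close to $Z(y)$ on the exponential scale along typical paths. Two obstacles remain. The function $F_y$ is not concave, so $g(y)$ cannot be found by gradient methods. Also, an error of $e^{o(N)}$ is far too large for a plug-in version of the ideal transition to be accurate in total variation. The next section deals with both.

\section{Sequential candidate-augmented importance sampling}\label{sec:alg}

\subsection{Deterministic parameters}

For a small absolute constant $\alpha>0$, put
\begin{equation}\label{eq:par}
\begin{gathered}
r=\lceil N^\alpha\rceil^{-1},\qquad\tau=r^5,\qquad K=r^{-6},\qquad T=K\tau=r^{-1},\\
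\rho=r^{15},\qquad\delta=\rho^5,\qquad M=\lceil e^{Nr}\rceil,\qquad n=\lceil e^{6Nr}\rceil .
\end{gathered}
\end{equation}
Here $r$ is the radius of a cluster, $\rho$ is the resolution of the local search, and $\delta$ is the tolerance for near-maximizers. Each block uses $M$ candidates, and there are $n$ replications.

The symbol $\epsilon$ denotes a \emph{negligible} quantity. This means a deterministic bound $N^{-b}$, where $b>0$ is an absolute constant that does not depend on $\alpha$ and may change from line to line. For each fixed $j$ and small enough $\alpha$, the quantity $Cr^{-j}\epsilon^{1/j}\log N$ is again negligible. Only finitely many negligible quantities occur below. We fix $\alpha$ so small that all of them are at most $\delta$.

\subsection{The guide}

The guide is computed from a list of points of $\cC$. The list is maintained by a local search, constructed in Appendix~\ref{app:search}.

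\begin{lemma}[Local search]\label{lem:refine}
There is a deterministic procedure which, given $A$, $y\in\R^N$ and $m_0\in\cC$, returns a nonempty finite list $\Refine(y,m_0)\subset\cC$. For typical $A$ the following holds for all $y$ and $m_0$. The procedure takes at most $\exp(Cr^{1/4}N)$ operations, and every $m\in\cN(y,\delta)$ with $\|m-m_0\|\le3r$ is within distance $\rho$ of the list.
\end{lemma}

For a list $\cS$, define $\Upd(y,\cS)$ as follows. Scan $\bigcup_{m_0\in\cS}\Refine(y,m_0)$ in decreasing order of $F_y$. Accept a point if its distance from every previously accepted point exceeds $r$, and stop once $\lfloor e^{Nr}\rfloor$ points have been accepted. Call $y$ \emph{regular} if $\|y\|\le r^{-4}$ and every $r$-separated subset of $\cN(y,\tau)$ has at most $e^{Nr}$ points.

\begin{lemma}[Tracking]\label{lem:track}
Let $A$ be typical and $y$ regular, and let $m\in\cN(y,\delta)$ be within distance $3r$ of $\cS$. Then $m$ is within distance $2r$ of $\cS'=\Upd(y,\cS)$, and $\max_{\cS'}F_y\ge g(y)-r^7$.
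\end{lemma}

\begin{proof}
The scanned set contains a point $m'$ with $\|m'-m\|\le\rho$. By \eqref{eq:holder},
\[
g(y)-F_y(m')\le\delta+C\rho^{1/2}+r^{-4}\rho\le r^7 .
\]
The first point of the scan is accepted, which proves the second claim. The point $m'$ and all points before it lie in $\cN(y,\tau)$. If $m'$ is farther than $r$ from all those accepted, regularity shows that the cap has not been reached, so $m'$ is accepted. In either case $m$ is within $r+\rho$ of $\cS'$.
\end{proof}

Let $\cS_0$ be the result of applying $\Upd(0,\cdot)$ to the list $\{0\}$ a total of $r^{-3}$ times. Along a path $y_0=0,y_1,\dots$, set
\begin{equation}\label{eq:guide}
\cS_{k+1}=\Upd(y_{k+1},\cS_k),\qquad \widehat h_k=\exp\Bigl\{N\max_{\cS_k}F_{y_k}-Nt_k/2\Bigr\}.
\end{equation}
The guide $\widehat h_k$ is a positive deterministic function of $(y_0,\dots,y_k)$, and it never exceeds $e^{Ng(y_k)-Nt_k/2}$.

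\subsection{Candidate cloud and proper weight}

Let $\pi_y(\sigma)=\prod_ie^{y_i\sigma_i}/(2\cosh y_i)$.

\medskip
\noindent\textbf{Algorithm 1. Candidate augmentation with a TAP guide}

\noindent\textbf{Input:} $\beta$ and $A$.
\begin{enumerate}
\item Compute $\cS_0$, and set $y_0=0$ and $\cW=1$.
\item For $k=0,\dots,K-1$:
\begin{enumerate}
\item Draw $Y^1,\dots,Y^M$ independently from the normal law with mean $y_k$ and covariance $\tau I$. Let $u_i=\widehat h_{k+1}(y_0,\dots,y_k,Y^i)$ and $\bar u=M^{-1}\sum_iu_i$.
\item Select $I=i$ with probability $u_i/(M\bar u)$.
\item Set $y_{k+1}=Y^I$, keep its list $\cS_{k+1}$, and multiply $\cW$ by $\bar u/u_I$.
\end{enumerate}
\item Draw $\sigma\sim\pi_{y_K}$ and set $\widehat Z=\cW\,e^{H(\sigma)+y_K\cdot\sigma-NT/2}/\pi_{y_K}(\sigma)$.
\item Run steps 1--3 independently $n$ times, obtaining $(\widehat Z_j,\sigma^j)_{j\le n}$.
\end{enumerate}
\noindent\textbf{Output:} $\overline Z=n^{-1}\sum_j\widehat Z_j$, and $\bar\sigma=\sigma^j$ with probability $\widehat Z_j/(n\overline Z)$.
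\medskip

We write $\Psi$ for the law of the algorithm given $A$. Work is counted in the model of Appendix~\ref{app:model}.

\begin{proposition}[Total work]\label{prop:work}
For typical $A$, Algorithm~1 takes at most $\exp(N^{1-\alpha/5})$ operations.
\end{proposition}

\begin{proof}
Every list has at most $e^{Nr}$ points, so one update costs $\exp(Cr^{1/4}N)$ by Lemma~\ref{lem:refine}. There are $n(r^{-3}+KM)\le e^{8Nr}$ updates. The preprocessing in Appendix~\ref{app:model} costs $e^{C\sqrt N}$.
\end{proof}

\section{Exactness and unbiasedness}\label{sec:exact}

The identities of this section and the next hold for every $A$. They are the counterparts of those in \cite[Sections 4 and 5]{BDL}.

\begin{lemma}[One-step proper weighting]\label{lem:pw}
Condition on the algorithm before block $k$. For every measurable $f\ge0$,
\[
\E_\Psi[(\bar u/u_I)f(Y^I)]=\E f(Y^1).
\]
\end{lemma}

\begin{proof}
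Averaging over $I$ gives $M^{-1}\sum_if(Y^i)$.
\end{proof}

\begin{theorem}[Unbiasedness]\label{thm:unb}
For every measurable function $f\ge0$ of the path $\mathbf y=(y_0,\dots,y_K)$ and of $\sigma$,
\[
\E_\Psi[\widehat Zf(\mathbf y,\sigma)]=Z\,\E_\Q f(\mathbf y,\sigma).
\]
\end{theorem}

\begin{proof}
We have $\widehat Z=\cW h_K\mu_{y_K}(\sigma)/\pi_{y_K}(\sigma)$. Sum over $\sigma$ and apply Lemma~\ref{lem:pw} backward through the blocks. The result is $\E_\W[h_K\sum_\sigma\mu_{y_K}(\sigma)f(\mathbf y,\sigma)]=Z\,\E_\Q f$.
\end{proof}

\section{Second-moment decomposition}\label{sec:second}

Let $\bar h_k=\E_\W[\widehat h_{k+1}\mid y_0,\dots,y_k]$ be the mean score of a fresh candidate.

\begin{lemma}[Diagonal and off-diagonal terms]\label{lem:pair}
In the setting of Lemma~\ref{lem:pw},
\[
\E_\Psi[(\bar u/u_I)^2f(Y^I)]=\E\Bigl[\Bigl(\frac1M+\Bigl(1-\frac1M\Bigr)\frac{\bar h_k}{u_1}\Bigr)f(Y^1)\Bigr].
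\]
\end{lemma}

\begin{proof}
Averaging over $I$ gives $M^{-2}\sum_{i,j}(u_j/u_i)f(Y^i)$. For $j\ne i$, the score $u_j$ is independent of $Y^i$ and has mean $\bar h_k$.
\end{proof}

\begin{theorem}[Exact second moment]\label{thm:second}
For every measurable set $\sG$ of pairs $(\mathbf y,\sigma)$,
\[
\frac{\E_\Psi[\widehat Z^2\ind_\sG]}{Z^2}
=\E_\Q\Bigl[\ind_\sG\,\frac{\mu_{y_K}(\sigma)}{\pi_{y_K}(\sigma)}\prod_{k<K}\Bigl(\frac{h_{k+1}}{Mh_k}+\Bigl(1-\frac1M\Bigr)\frac{\bar h_k}{h_k}\,\frac{h_{k+1}}{\widehat h_{k+1}}\Bigr)\Bigr].
\]
\end{theorem}

\begin{proof}
Argue as for Theorem~\ref{thm:unb}, using Lemma~\ref{lem:pair}. One factor $h_K$ changes $\W$ into $Z\Q$. Write the other as $Z\prod_kh_{k+1}/h_k$.
\end{proof}

It remains to bound $\bar h_k/h_k$ and $h_k/\widehat h_k$ on a set of nearly full $\Q$-measure.

\section{Subexponential efficiency}\label{sec:eff}

We first compare $g(y)$ with $\log Z(y)$. We then construct a chain of near-maximizers for the list to follow, and finally insert the estimates into Theorem~\ref{thm:second}.

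\subsection{Accuracy of the TAP maximum}

By Lemma~\ref{lem:scalar}(b), the function $\Delta(s)=s-\Gamma(s)$ increases from $0$ to $\infty$ on $[q_*,\infty)$, and
\begin{equation}\label{eq:Delta}
\Delta(s')-\Delta(s)\ge c\min\{s'-s,(s'-s)^2\},\qquad s'\ge s\ge q_* .
\end{equation}
Define $q(t)=\Gamma(\Delta^{-1}(t/\beta^2))$. This is the unique solution $q\ge q_*$ of $q=\Gamma(q+t/\beta^2)$, and
\begin{equation}\label{eq:qt}
q(0)=q_*,\qquad|q(t)-q(t')|\le C|t-t'|^{1/2}.
\end{equation}
The next bound controls the mean score. It also shows that only points with $\|m\|^2$ close to $q(t)$ matter at time $t>0$.

\begin{proposition}[First moment of the guide]\label{prop:first}
There is $c_0=c_0(\beta)>0$ such that, for typical $A$ and all $t\in[0,N]$,
\[
\E_B\exp\Bigl\{N\max_{m\in\cC}\Bigl[F_{B_t}(m)+c_0(t\wedge1)\bigl|\|m\|^2-q(t)\bigr|^{16}\Bigr]-\frac{Nt}2\Bigr\}\le Ze^{N^{4/5}}.
\]
\end{proposition}

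For a probability measure $\nu$ on $\cC$ with mean $m$, let $\sv(\nu)$ be the variance of $\ip u{u'}$ for independent $u,u'\sim\nu$. Expanding around $m$ gives
\begin{equation}\label{eq:var}
\sv(\nu)=2\,\E\ip{u-m}m^2+\E\ip{u-m}{u'-m}^2 .
\end{equation}
The following is a quantitative form of the TAP upper bound of \cite{CPS}. Its proof uses Subag's uniform concentration argument \cite{Sub}. Here $\Ent$ denotes Shannon entropy.

\begin{proposition}[Barycenters]\label{prop:bary}
Let $\kappa\ge1/N$ be negligible. For typical $A$, every $\nu$ with mean $m$ and $\sv(\nu)\le\kappa$ satisfies the following.
\begin{enumerate}
\item[(a)] If $\nu$ is supported on $\Sigma$, then $N^{-1}(\E_\nu H+\Ent\nu)\le F(m)+C\kappa^{1/4}\log N$.
\item[(b)] If $\nu$ is supported on $\{u\in\G:|\|u\|^2-q_*|\le\kappa\}$, then $\E_\nu F\le F(m)+C\kappa^{1/4}\log N$.
\end{enumerate}
\end{proposition}

Both propositions are proved in Appendix~\ref{app:tech}.

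Localization produces measures with small $\sv$. Let $\sigma\sim\nu$ on $\Sigma$, let $y(t)=t\sigma+B_t$, and let $\nu_t\propto e^{y(t)\cdot\sigma}\nu$ be the posterior. Its mean is a martingale with differential $\Cov(\nu_t)\dd\widetilde B_t$ for a Brownian motion $\widetilde B$ \cite{Eld}. Hence $\int_0^\infty\E\|\Cov(\nu_t)\|_F^2\dd t\le N$. By \eqref{eq:var}, $\sv(\nu_t)\le3\|\Cov(\nu_t)\|_F/N$. Therefore
\begin{equation}\label{eq:pin}
\text{every interval of length $s$ contains a deterministic $t$ with }\ \E\,\sv(\nu_t)\le3(Ns)^{-1/2}.
\end{equation}

\begin{corollary}\label{cor:lower}
For typical $A$ and all $y\in\R^N$, $N^{-1}\log Z(y)\le g(y)+\epsilon$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:pin} to $\nu=\mu_y$ on $[0,N^{-1/2}]$. By Markov's inequality there is $y'$ with $\|y'-y\|\le N^{-1/8}$ and $\sv(\mu_{y'})\le N^{-1/8}$. Let $m$ be the mean of $\mu_{y'}$. Then
\[
\log Z(y')=\E_{\mu_{y'}}H+\Ent\mu_{y'}+y'\cdot m\le N(F_{y'}(m)+\epsilon)
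\]
by Proposition~\ref{prop:bary}(a). Now use the Lipschitz bounds for $g$ and $N^{-1}\log Z$.
\end{proof}

\subsection{From the origin to a pure state}

In the picture of M\'ezard and Virasoro \cite{MV}, each pure state has ancestors at all smaller overlaps. We need this for \emph{every} near-maximizer of $F$ at level $q_*$, and without perturbing the Hamiltonian. We obtain it by running Guerra's interpolation on the set of possible exceptions. The remainder of this interpolation is also the source of overlap information in \cite{Tal,AL}.

\begin{proposition}[Ancestors]\label{prop:anc}
Let $\delta_0\ge N^{-1/4}$ be negligible. There is a negligible $\epsilon$ such that the following holds for typical $A$. Every $m\in\cC$ with $F(m)\ge\sP-\delta_0$ and $|\|m\|^2-q_*|\le\delta_0$ can be reached from $0$ in $r^{-3}$ steps of length at most $r$, through points where $F\ge\sP-\epsilon$.
\end{proposition}

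\begin{proof}
Put $\theta=\delta_0^{1/2}$, $\eta=\delta_0^{1/6}$ and $\kappa=\eta^{1/2}$. Write $A=\sqrt{1-\eta}\,A'+\sqrt\eta\,A''$ with independent GOE matrices. Let $H',H''$ be their Hamiltonians and let $F'=H'/N+V$. When both matrices have norm at most $3$, we have $|F-F'|\le C_1\sqrt\eta$ on $\cC$. Assume that $A'$ satisfies Proposition~\ref{prop:bary} for this $\kappa$.

\medskip\noindent\textit{Step 1: the exceptional set.}
Let $U=\{u\in\G:|\|u\|^2-q_*|\le2\delta_0\}$ and $\epsilon_1=2\delta_0+C_1\sqrt\eta$. Let $\epsilon_2$ be the sum of $\epsilon_1$ and the error in Proposition~\ref{prop:bary}(b). Call $u$ \emph{reachable} if it can be reached from $0$ in fewer than $r^{-3}$ steps of length at most $r$, through points where $F'\ge\sP-\epsilon_2$. Let
\[
\cB=\{u\in U:F'(u)\ge\sP-\epsilon_1,\ u\text{ is not reachable}\}.
\]
This set depends only on $A'$. We claim that, with probability at least $1-e^{-c\sqrt N}$,
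\begin{equation}\label{eq:claim}
F<\sP-2\delta_0\quad\text{on }\cB .
\end{equation}
The proposition follows from the claim. Indeed, the grid point nearest to $m$ lies in $U$ and has $F\ge\sP-2\delta_0$, hence $F'\ge\sP-\epsilon_1$. It is not in $\cB$, so it is reachable.

Suppose that $\cB\ne\varnothing$. We use the interpolation in the proof of Lemma~\ref{lem:guerra} for $\max_\cB(H+NV)$, with $\ell=q_*$, $\gamma=2\delta_0$, $k=N$ and
\[
s_j=jq_*/N,\qquad z_j=(1-\theta)\zeta(s_j)+\theta(j+1)/N\quad(0\le j<N).
\]
Thus $z_j-z_{j-1}\ge\theta/N$ and $\|z-\zeta\|_{L^1[0,q_*]}\le2\theta$. For $v\in[1-\eta,1]$, replace $\sqrt vH$ by $\sqrt{1-\eta}\,H'+\sqrt{v-1+\eta}\,H''$ and condition on $A'$. Denote the resulting function by $\Upsilon_\cB(v)$. Identity \eqref{eq:guerra} holds for it, because the integration by parts involves only $H''$ and the auxiliary fields.

\medskip\noindent\textit{Step 2: the remainder cannot be small.}
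We show that, for every $v$ and every $A''$,
\begin{equation}\label{eq:rem}
\frac1N\sum_{j<N}\E_j(\ip u{u'}-s_j)^2\ge\eta .
\end{equation}
Let $\nu_j$ be the conditional law of $u$ given $G_0,\dots,G_{j-1}$ under the tilted measure, and let $m_j$ be its mean. The $j$th summand equals $\E[\sv(\nu_j)+(\|m_j\|^2-s_j)^2]$.

Suppose that \eqref{eq:rem} fails. Split the indices into $4r^{-2}$ consecutive groups of nearly equal size. In each group choose an index whose summand is at most $8\eta/r^2$. For a chosen $j$, let $m_j^+$ be the mean at the next chosen index, with $m_j^+=u$ for the last one. The variable $\ip{m_j^+-m_j}{m_j}$ is a conditional expectation of $\ip{u-m_j}{m_j}$, so by \eqref{eq:var} its second moment is at most $\E\,\sv(\nu_j)$. By Markov's inequality, with probability at least $1-C\sqrt\eta/r^4>0$, all chosen $j$ satisfy
\[
\sv(\nu_j)\le\kappa,\qquad(\|m_j\|^2-s_j)^2\le\kappa,\qquad\ip{m_j^+-m_j}{m_j}^2\le\kappa .
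\]
On this event the first chosen mean has norm at most $r$, and
\begin{equation}\label{eq:pyth}
\|m_j^+-m_j\|^2=\|m_j^+\|^2-\|m_j\|^2-2\ip{m_j^+-m_j}{m_j}\le\tfrac23r^2+C\sqrt\kappa\le r^2 .
\end{equation}
Since $\nu_j$ is supported on $\cB$, Proposition~\ref{prop:bary}(b) for $A'$ gives $F'(m_j)\ge\sP-\epsilon_2$. Thus the sampled point $u\in\cB$ is reachable. This contradiction proves \eqref{eq:rem}.

\medskip\noindent\textit{Step 3: integration.}
By \eqref{eq:guerra}, \eqref{eq:rem} and $\cB\subset U$,
\[
\E[\max_\cB F\mid A']\le\Upsilon_\cB(1)\le\Upsilon_U(1-\eta)+C\delta_0-\tfrac{\beta^2}4\theta\eta^2 .
\]
The mean of $\Upsilon_U(1-\eta)$ over $A'$ is the unconditioned interpolation at $v=1-\eta$. Bound it by \eqref{eq:gbound} with terminal function $\Phi(q_*,\cdot)-\hb\int_{q_*}^1s\zeta\dd s+C\delta_0$, and then apply Lemma~\ref{lem:scalar}(c). This gives $\sP+C\theta^2+C\delta_0\log N$.

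Apply Gaussian concentration to $\Upsilon_U(1-\eta)$ as a function of $A'$, and to $\max_\cB F$ as a function of $A''$. Outside an event of probability $2e^{-cN\delta_0^2}$,
\[
\max_\cB F\le\sP+C\delta_0\log N-c\,\delta_0^{5/6}<\sP-2\delta_0 .
\]
This proves \eqref{eq:claim}.
\end{proof}

\subsection{Continuation along the localization path}

Say that a path $\mathbf y$ has an \emph{$x$-chain} if there are $m_k\in\cN(y_k,x)$, $0\le k\le K$, with $\|m_{k+1}-m_k\|\le r$ and $|\|m_0\|^2-q_*|\le x$.

\begin{proposition}[Chains]\label{prop:chain}
There is a negligible $\epsilon$ such that, for typical $A$, the path has an $\epsilon$-chain with $\Q$-probability at least $1-2\exp(-N^{3/4}/2)$.
\end{proposition}

\begin{proof}
\textit{Step 1: conditioned priors.}
Let $\cB\subset\Sigma$ be any set with $\mu(\cB)\ge e^{-N^{3/4}}$. Draw $\sigma$ from $\nu=\mu(\cdot\mid\cB)$ and let $y(t)=t\sigma+B_t$. We show that an $\epsilon$-chain exists with probability $1-o(1)$, uniformly in $\cB$.

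Put $\kappa=N^{-1/8}$ and $s=N^{-1/64}$. By \eqref{eq:pin}, choose $t_k'\in[t_k+s,t_k+2s]$ with $\E\,\sv(\nu_{t_k'})\le N^{-1/4}$. Let $y_k'=y(t_k')$, and let $m_k$ be the mean of $\nu_{t_k'}$. As in Step~2 of the previous proof, with probability $1-o(1)$ we have, for all $k$,
\[
\sv(\nu_{t_k'})\le\kappa,\qquad\ip{m_{k+1}-m_k}{m_k}^2\le\kappa .
\]
A Gaussian tail bound also gives $\|y_k'-y_k\|\le2\sqrt s$ for all $k$.

Let $Z_\cB(y)$ be the partition function restricted to $\cB$. The density of $y(t)$ with respect to the law of $B_t$ is $Z_\cB(y)e^{-Nt/2}/Z_\cB(0)$, and $Z_\cB(0)\ge Ze^{-N^{3/4}}$. By Proposition~\ref{prop:first} and Markov's inequality, with probability $1-o(1)$ we have, for all $k$,
\begin{align*}
\max_{m}\Bigl[F_{y_k'}(m)+c_0s\bigl|\|m\|^2-q(t_k')\bigr|^{16}\Bigr]
&\le\frac{\log Z_\cB(y_k')}N+3N^{-1/5}\\
&\le F_{y_k'}(m_k)+CN^{-1/32}\log N .
\end{align*}
The second inequality is Proposition~\ref{prop:bary}(a). Dropping the penalty and using \eqref{eq:holder} gives $m_k\in\cN(y_k,\epsilon)$. Taking $m=m_k$ gives $|\|m_k\|^2-q(t_k')|\le\epsilon$. By \eqref{eq:qt} and the identity in \eqref{eq:pyth}, it follows that $|\|m_0\|^2-q_*|\le\epsilon$ and $\|m_{k+1}-m_k\|^2\le C\sqrt\tau+\epsilon\le r^2$.

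\medskip\noindent\textit{Step 2: amplification.}
Now let $\cB$ be the set of $\sigma$ for which the conditional probability of an $\epsilon$-chain is less than $1/2$. Step~1 forces $\mu(\cB)<e^{-N^{3/4}}$.

Fix $\sigma\notin\cB$. The path is a function of $NK$ standard normal variables. By Gaussian isoperimetry, with probability at least $1-\exp(-N^{3/4}/2)$ they lie within Euclidean distance $N^{3/8}$ of values for which an $\epsilon$-chain exists. Such a change moves each $y_k$ by at most $\sqrt TN^{-1/8}$ in the norm $\|\cdot\|$. By \eqref{eq:holder}, the same points form an $(\epsilon+2\sqrt TN^{-1/8})$-chain.
\end{proof}

\subsection{Final assembly}

Let $\sG$ be the set of $(\mathbf y,\sigma)$ with the following properties.
\begin{enumerate}
\item[(G1)] The path has an $\epsilon$-chain, with $\epsilon$ as in Proposition~\ref{prop:chain}.
\item[(G2)] $\E_Be^{Ng(y_k+B_\tau)-N\tau/2}\le Z(y_k)e^{N\delta}$ for $0\le k\le K$, where $B$ is a fresh Brownian motion.
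\item[(G3)] $\|y_{k+1}-y_k\|\le2\sqrt\tau$ for $k<K$.
\item[(G4)] $\pi_{y_K}(\sigma)\ge e^{-Nr}$.
\end{enumerate}

\begin{lemma}[Good paths]\label{lem:good}
For typical $A$, we have $\Q(\sG^c)\le e^{-N^{2/3}}$ and $\E_\Psi[\widehat Z^2\ind_\sG]\le Z^2e^{5Nr}$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:chain} covers (G1). By Proposition~\ref{prop:first} at time $t_k+\tau$, the left side of (G2) divided by $Z(y_k)$ has $\Q$-mean at most $e^{N^{4/5}}$. So (G2) fails with probability at most $(K+1)e^{-N^{4/5}}$. Property (G3) fails with probability at most $Ke^{-cN}$. For (G4), the variables $\sigma_iy_{K,i}$ are independent normals with mean and variance $T$, so
\[
\E_\Q\,\pi_{y_K}(\sigma)^{-1/2}\le\E_\Q\prod_i(1+e^{-\sigma_iy_{K,i}})=(1+e^{-T/2})^N .
\]
Hence (G4) fails with probability at most $e^{-Nr/3}$. This proves the first bound.

Fix $(\mathbf y,\sigma)\in\sG$. We check that every $y_k$ is regular. By (G3), $\|y_k\|\le2K\sqrt\tau\le r^{-4}$. By (G2), Jensen's inequality and Corollary~\ref{cor:lower},
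\[
g(y_k)-\tau+\E\sup_{m\in\cN(y_k,\tau)}\ip{B_\tau}m\le\E\,g(y_k+B_\tau)\le g(y_k)+\tau/2+2\delta .
\]
Thus $\E\sup_{\cN(y_k,\tau)}\ip{B_1}m\le2\sqrt\tau$. By Sudakov's minoration, an $r$-separated subset of $\cN(y_k,\tau)$ has at most $\exp(CN\tau/r^2)\le e^{Nr}$ points.

Let $(m_k)$ be the chain in (G1). Then $F(m_0)\ge F(0)-\epsilon=\sP-\epsilon$, so Proposition~\ref{prop:anc} joins $0$ to $m_0$. All points on the way lie in $\cN(0,\delta)$, because $g(0)\le\sP+\epsilon$ by \eqref{eq:Z} and Proposition~\ref{prop:first} at $t=0$. Apply Lemma~\ref{lem:track} inductively, first along these points and then along $m_1,\dots,m_K$. At each stage the current point is within $2r$ of the list, so the next is within $3r$. We obtain $\max_{\cS_k}F_{y_k}\ge g(y_k)-r^7$ for all $k$.

Corollary~\ref{cor:lower}, (G2) and (G3) now give, respectively,
\[
\frac{h_{k+1}}{\widehat h_{k+1}}\le e^{N(\delta+r^7)},\qquad\frac{\bar h_k}{h_k}\le e^{N\delta},\qquad\frac{h_{k+1}}{h_k}\le e^{2N\sqrt\tau}\le M .
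\]
Each of the $K=r^{-6}$ factors in Theorem~\ref{thm:second} is therefore at most $1+e^{3Nr^7}\le e^{4Nr^7}$. By (G4), the remaining ratio is at most $e^{Nr}$.
\end{proof}

\begin{theorem}[Sampling and counting in subexponential time]\label{thm:main}
There is an absolute constant $c_*>0$ with the following property. Fix $\beta>1$. For all large $N$, with probability at least $1-e^{-c(\beta)\sqrt N}$ over $A$, Algorithm~1 takes at most $\exp(N^{1-c_*})$ operations, and its output satisfies
\[
\E_\Psi\overline Z=Z,\qquad\Psi\bigl\{|\overline Z/Z-1|>e^{-\sqrt N}\bigr\}\le e^{-\sqrt N},\qquad\|\mathrm{Law}(\bar\sigma)-\mu\|_{\rm TV}\le e^{-\sqrt N}.
\]
\end{theorem}

\begin{proof}
Take $c_*=\alpha/5$ in Proposition~\ref{prop:work}. Unbiasedness is Theorem~\ref{thm:unb}. Split each $\widehat Z_j$ according to whether its pair lies in $\sG$. The part outside $\sG$ has mean $Z\Q(\sG^c)$, and Lemma~\ref{lem:good} bounds the variance of the other part. Hence
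\[
\E_\Psi|\overline Z/Z-1|\le2\Q(\sG^c)+(e^{5Nr}/n)^{1/2}\le3e^{-N^{2/3}} .
\]
Markov's inequality gives the bound for $\overline Z$. For any $S\subset\Sigma$, Theorem~\ref{thm:unb} gives
\[
\bigl|\Psi\{\bar\sigma\in S\}-\mu(S)\bigr|
=\Bigl|\E_\Psi\Bigl[\Bigl(\frac1{\overline Z}-\frac1Z\Bigr)\frac1n\sum_j\widehat Z_j\ind_S(\sigma^j)\Bigr]\Bigr|\le\E_\Psi|1-\overline Z/Z| .\qedhere
\]
\end{proof}

\section{Discussion and future directions}\label{sec:disc}

Theorem~\ref{thm:main} shows that sampling and counting in the zero-field SK model do not require exponential time at any fixed $\beta>1$. It is consistent with \cite{AMS}, which implies that our sampler is not stable in $A$. It does not decide whether polynomial time is possible. For Glauber dynamics, a stretched-exponential lower bound is known even from typical initial states \cite{OAIlow}. Our constant $c_*$ is very small, and the algorithm is not meant for practical use. The prediction $\exp(N^{1/3+o(1)})$ for the dynamics, discussed in \cite{Sel}, is a natural target.

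Two properties of the Parisi solution drive the proof. The identity $\Gamma(s)=s$ on $[0,q_*]$ connects the pure states to the origin. The inequality $\Gamma'<1$ beyond $q_*$ keeps the posterior mean from jumping during localization. It would be interesting to treat mixed $p$-spin models with both properties. A nonzero external field needs a further argument, because our proof of the second property uses symmetry.

\appendix

\section{Local search and the operation model}

\subsection{Construction of the local search}\label{app:search}

Near-maximizers approximately solve a coordinatewise equation. Its linearization has few soft directions, and we enumerate them. Enumeration of a low-dimensional eigenspace is a known source of subexponential algorithms; see \cite{ABS}.

\begin{lemma}[Approximate TAP equation]\label{lem:tap}
Let $\|A\|_{\rm op}\le3$, $m\in\cN(y,\delta)$ and $q=\|m\|^2$. There is $b\in[0,\beta^2]$ such that
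\[
\bigl\|m-\varphi\bigl(q,(\beta A-b)m+y\bigr)\bigr\|\le C\delta^{1/3},
\]
where $\varphi(q,\cdot)$ acts coordinatewise.
\end{lemma}

\begin{proof}
Let $\chi$ be as in Lemma~\ref{lem:scalar}(a). For $m'\in\cC$ and $q'=\|m'\|^2$, that lemma gives
\[
V(m')=\avg_i\Lambda(q,m_i')-\hb\int_q^1s\zeta\dd s-\hb\int_q^{q'}\bigl[\avg_i\chi(s,m_i')+\zeta(s)(q'-s)\bigr]\dd s .
\]
Put $b=\beta^2\avg_i\chi(q,m_i)$ and $w=(\beta A-b)m+y$. Since $\chi$ is $\frac12$-H\"older,
\[
F_y(m')-F_y(m)=\avg_i\bigl[\Lambda(q,m_i')-\Lambda(q,m_i)+w_i(m_i'-m_i)\bigr]+O(\|m'-m\|^{3/2}).
\]
The function $a\mapsto\Lambda(q,a)+w_ia$ is $1$-strongly concave, with maximum at $\varphi(q,w_i)$. Let $d=\|\varphi(q,w)-m\|$ and take $m'=m+\theta(\varphi(q,w)-m)$ with $\theta\in[0,1]$. Then $\delta\ge\theta d^2/2-C(\theta d)^{3/2}$. The choice $\theta=cd$ with small $c$ gives $d^3\le C\delta$.
\end{proof}

\begin{lemma}[Few soft directions]\label{lem:soft}
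For typical $A$ the following holds. For every diagonal $D$ with entries in $\{1/N,2/N,\dots,1\}$, every $b\in[0,\beta^2]\cap N^{-1}\mathbb Z$ and every $\eta\in[N^{-1/5},1/2]$, the matrix $J=I-D(\beta A-b)$ has at most $C\eta N$ singular values in $[0,\eta]$.
\end{lemma}

\begin{proof}
It is enough to treat dyadic $\eta$. Suppose $\|Jv\|\le\eta\|v\|$ on a subspace, and put $v'=v-Jv=D(\beta A-b)v$. Then $\|v'\|\ge\|v\|/2$ and
\[
(D^{-1}+b-\beta A)v'=(\beta A-b)Jv .
\]
So the dimension of the subspace is at most the number of eigenvalues of the symmetric matrix $S=D^{-1}+b-\beta A$ in $[-C_2\eta,C_2\eta]$, for a constant $C_2$.

Let $f$ be the piecewise linear function that equals $1$ on this interval and vanishes outside its double. By the Wegner estimate of \cite{APSSS}, any deterministic symmetric matrix plus $A$ has on average at most $CN|\mathcal I|$ eigenvalues in an interval $\mathcal I$. Thus $\E\operatorname{Tr}f(S)\le C\eta N$. By the Hoffman--Wielandt inequality, $\operatorname{Tr}f(S)$ is a $C/\eta$-Lipschitz function of the standard normal variables defining $A$. It therefore exceeds its mean by $\eta N$ with probability at most $e^{-c\eta^4N^2}\le e^{-cN^{6/5}}$. There are only $e^{CN\log N}$ triples $(D,b,\eta)$.
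\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refine}]
Let $\rho\le s\le3r$. Given a center $m_0$, we construct in $\exp(Cs^{1/4}N)$ operations a list that comes within $s/2$ of every $m\in\cN(y,\delta)$ with $\|m-m_0\|\le s$. The lemma follows by applying this recursively for $s=3r,3r/2,\dots$ until the radius is at most $\rho$. The exponents form a geometric series with sum $Cr^{1/4}N$.

Enumerate the values $q,b$ of Lemma~\ref{lem:tap}, rounded down to multiples of $1/N$. For the correct pair, the residual in that lemma is at most $C\delta^{1/3}+C/N\le Cs^{3/2}$. Put $w=(\beta A-b)m_0+y$ and $v=(\beta A-b)(m-m_0)$, so that $\|v\|\le Cs$. Let $D$ have entries $\varphi_x(q,w_i)$, rounded up to multiples of $1/N$, and let $J=I-D(\beta A-b)$.

The Taylor remainder $e_i=\varphi(q,w_i+v_i)-\varphi(q,w_i)-\varphi_x(q,w_i)v_i$ satisfies $|e_i|\le C\min(v_i^2,|v_i|)$. Let $e'$ be its restriction to $\{i:|v_i|>\sqrt s\}$. Then $e'$ has at most $CsN$ nonzero entries, $\|e'\|\le Cs$, and $\|e-e'\|\le Cs^{3/2}$. Consequently
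\[
\bigl\|J(m-m_0)-(\varphi(q,w)-m_0+e')\bigr\|\le Cs^{3/2}.
\]

Enumerate the support of $e'$ and an $s^{3/2}$-net of its possible values. This gives $\exp(Cs\log(1/s)N)$ choices. Let $E$ be the span of the right singular vectors of $J$ with singular value at most $s^{1/4}$. For the correct choice, inverting $J$ on $E^\perp$ recovers the component of $m-m_0$ in $E^\perp$ with error $Cs^{5/4}\le s/4$.

For the component in $E$, enumerate an $(s/4)$-net of the ball of radius $s$. By Lemma~\ref{lem:soft} it has $\exp(Cs^{1/4}N)$ points. All nets can be taken from cubic lattices and listed at polynomial cost per point. Finally, project each resulting point onto $\cC$, which does not increase its distance from $m$.
\end{proof}

\subsection{Operation model and deterministic preprocessing}\label{app:model}

As in \cite{BDL}, real arithmetic, comparisons, square roots, exponentials, logarithms, and normal or uniform draws have unit cost. A singular value decomposition is charged polynomial cost. So far we have treated $\varphi$, $\varphi_x$ and $V$ as known. We now compute them from $\beta$ with negligible error.

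Let $k=\lceil\sqrt N\rceil$. Enumerate the $e^{O(\sqrt N)}$ nondecreasing step functions $z:[0,1]\to[0,1]$ whose jump points and values are multiples of $1/k$. For each one, evaluate the Parisi functional $\mathcal P(z)$ to accuracy $1/N$ by running the Cole--Hopf recursion on a grid of polynomial size. Keep the best $z$. The functional is Lipschitz in $L^1$ \cite{Gue}, so $\mathcal P(z)\le\sP+CN^{-1/2}$.

To compare $z$ with $\zeta$, we quantify the strict convexity of \cite{AC2}. The control formula proved there states that the solution of \eqref{eq:pde} with coefficient $z$ has value
\[
\sup_{|v|\le1}\E\Bigl[\log2\cosh\Bigl(\beta^2\int_0^1zv\dd s+\beta W_1\Bigr)-\hb\int_0^1zv^2\dd s\Bigr]
\]
at $(0,0)$, where $v$ is adapted. For $z=\zeta$ the optimizer is $v_s=\varphi(s,X_s)$. Use this control for $z$, and put $Y=\beta^2\int_0^1(z-\zeta)v\dd s$, which is bounded. Taylor's formula gives
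\[
\mathcal P(z)-\sP\ge\hb\int_0^1(z-\zeta)(\Gamma(s)-s)\dd s+c\,\E[Y^2\sech^2X_1].
\]
The integrand vanishes on $[0,q_*]$ and is nonnegative beyond $q_*$. By Cauchy--Schwarz, $\E Y^2\le C(\E[Y^2\sech^2X_1])^{1/2}\le CN^{-1/4}$.

Let $R(s)=\int_s^1(z-\zeta)$. The martingale property gives $\E Y^2=\beta^4\int_0^1R^2\Gamma'\dd s\ge c\|R\|_{L^2}^2$. A monotone function with values in $[0,1]$ is within $Cl$ in $L^1$ of its moving average over windows of length $l$. Hence $\|z-\zeta\|_{L^1}\le C(l+\|R\|_{L^2}/l)$, and $l=N^{-1/16}$ gives $\|z-\zeta\|_{L^1}\le CN^{-1/16}$.

We can therefore evaluate $\Phi$ with negligible uniform error in polynomial time. The same holds for $\Lambda$ and $V$, and, by finite differences, for $\varphi$ and $\varphi_x$. In the local search these errors are absorbed in $Cs^{3/2}$, and Lemma~\ref{lem:soft} covers whichever rounded matrix $D$ results. In Lemmas~\ref{lem:track} and~\ref{lem:good} they are absorbed in the slack of order $r^7$. Sections~\ref{sec:exact} and~\ref{sec:second} hold for any positive guide. Thus Theorem~\ref{thm:main} needs no oracle for the Parisi measure.

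\section{Technical details}\label{app:tech}

For a Lipschitz function $\psi$ and a nondecreasing $z:[0,\ell]\to[0,1]$, let $\psi^z$ solve \eqref{eq:pde} on $[0,\ell]$ with coefficient $z$ and terminal value $\psi$.

\begin{lemma}[Scalar estimates]\label{lem:scalar}\leavevmode
\begin{enumerate}
\item[(a)] The map $\varphi(q,\cdot)$ has an inverse $x(q,\cdot)$ on $(-1,1)$, and $|x(q,a)|\le C-\log(1-|a|)$. The function $\Lambda(q,\cdot)$ is $1$-strongly concave, and $\Phi(q,x)=\max_a\{ax+\Lambda(q,a)\}$. Both $\Lambda$ and $\chi(q,a)=\Phi_{xx}(q,x(q,a))$ are $\frac12$-H\"older on $[0,1]\times[-1,1]$. For $q\ne q_*$, $\partial_q\Lambda=-\hb(\chi+\zeta(q)a^2)$.
\item[(b)] For $s\ge q_*$, $\Gamma'(s)\le e^{-\beta^2(s-q_*)/2}$.
\item[(c)] If $\ell=q_*$ and $\psi=\Phi(q_*,\cdot)$, then
\[
\psi^z(0,0)-\hb\int_0^{q_*}sz\dd s-\hb\int_{q_*}^1s\zeta\dd s\le\sP+C\|z-\zeta\|_{L^1[0,q_*]}^2 .
\]
\end{enumerate}
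\end{lemma}

\begin{proof}
(a) We have $\varphi(q,x)=\E[\tanh X_1\mid X_q=x]$, and $X$ has bounded drift. Hence $1-\varphi(q,x)\le Ce^{-2x}$, which bounds $x(q,a)$. Convex duality gives the formula for $\Phi$, together with $\partial_a\Lambda=-x(q,a)$ and $\partial_a^2\Lambda=-1/\chi\le-1$. The formula for $\partial_q\Lambda$ follows from \eqref{eq:pde} and the envelope theorem. These bounds show that $\Lambda$ is $\frac12$-H\"older.

Next, $\partial_a(\chi^2)=2\Phi_{xxx}$ is bounded, so $\chi$ is $\frac12$-H\"older in $a$ and extends to $a=\pm1$. By \eqref{eq:pde}, $\varphi$ and $\varphi_x$ are Lipschitz in time. With $a'=\varphi(q',x(q,a))$ we get $|a'-a|+|\chi(q',a')-\chi(q,a)|\le C|q'-q|$. This gives the H\"older bound in $q$.

(b) We use a log-concavity property that also appears in \cite{Lop}. First let $\zeta$ be a step function equal to $1$ on $[q_*,1]$, and write the density of $X_s$ as $e^{\zeta(s)\Phi(s,x)}\varrho_s(x)$. Where $\zeta$ is constant, $X$ is a Doob transform of Brownian motion, so $\varrho_s$ follows the heat flow. At a jump of size $d$, it is multiplied by $e^{-d\Phi(s,\cdot)}$. Both operations preserve evenness and log-concavity.

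Hence $f=\sech^3*\,\varrho_{q_*}$ is even and log-concave, and is maximal at $0$. Put $v=\beta^2(s-q_*)$. For a constant $C_3$ that does not depend on $s$,
\[
\Gamma'(s)=\beta^2\E\sech^4X_s=C_3e^{-v/2}\,\E f(W_v)\le C_3e^{-v/2}f(0)=e^{-v/2}\Gamma'(q_*).
\]
The inequality passes to the Parisi measure by approximation, since $X$ depends continuously on $\zeta\in L^1$ \cite[Section 2]{Lop}. Finally, $\Gamma'(q_*)=1$ by Proposition~\ref{prop:inputs}.

(c) Let $D=\psi^z-\Phi$. Its derivative $w=D_x$ vanishes at time $q_*$ and solves
\[
w_s+\hb w_{xx}+\beta^2z\psi^z_xw_x+\beta^2z\Phi_{xx}w+\beta^2(z-\zeta)\Phi_x\Phi_{xx}=0 .
\]
The Feynman--Kac formula gives $|w|\le C\|z-\zeta\|_{L^1}$. By It\^o's formula along $X$,
\[
D(0,0)=\hb\,\E\int_0^{q_*}\bigl[(z-\zeta)(\psi_x^z)^2+\zeta w^2\bigr](s,X_s)\dd s\le\hb\int_0^{q_*}(z-\zeta)\Gamma\dd s+C\|z-\zeta\|_{L^1}^2 .
\]
Now use $\Gamma(s)=s$ on $[0,q_*]$.
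\end{proof}

We next state Guerra's bound \cite{Gue} in a form that covers maxima as well as sums. A related interpolation for maxima of the TAP functional appears in \cite{Bou}. For a finite set $U\subset[-2,2]^N$ and a function $f$ on $U$, let
\[
\cL(f)=\log\int\exp\Bigl\{\max_{u\in U}[f(u)+w(u,y)]\Bigr\}\varpi(\mathrm dy).
\]
We need three cases. If $\varpi$ is a point mass, $\cL$ is a maximum. If $\varpi$ is counting measure on $U$ and $w(u,y)=-\infty$ for $u\ne y$, it is a log-partition function. In the third case $\varpi$ is Gaussian and $w$ is affine in $y$. In all cases $|\cL(f)-\cL(f')|\le\max|f-f'|$, so $\cL(H)/N$ deviates from its mean by $x$ with probability at most $2e^{-cNx^2}$.

\begin{lemma}[Guerra's bound]\label{lem:guerra}
Let $\ell\in[0,1]$ and $0<\gamma\le1$. Suppose that $\log|U|\le CN\log N$ and that $|\|u\|^2-\ell|\le\gamma$ on $U$. Suppose also that $\cL(u\mapsto x\cdot u)\le\sum_i\psi_i(x_i)$ for all $x\in\R^N$, with Lipschitz $\psi_i$. Then, for every nondecreasing $z:[0,\ell]\to[0,1]$, the quantity $N^{-1}\E\cL(H)$ is at most
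\begin{equation}\label{eq:gbound}
\avg_i\psi_i^z(0,0)-\hb\int_0^\ell sz(s)\dd s+C\gamma\log N .
\end{equation}
\end{lemma}

\begin{proof}
By continuity in $L^1$, we may assume $z=z_j>0$ on $[s_j,s_{j+1})$, where $0=s_0<\dots<s_k=\ell$. Put $z_{-1}=0$, $z_k=1$, $z_{k+1}=1/\gamma$ and $s_{k+1}=\ell$. Let $\cL_\gamma$ be $\cL$ with the maximum replaced by $\gamma\log\sum_ue^{(\cdot)/\gamma}$. Then $0\le\cL_\gamma-\cL\le\gamma\log|U|$.

Take independent standard normal vectors $G_0,\dots,G_{k-1}$. For $v\in[0,1]$, define
\[
\Theta_k=\cL_\gamma\Bigl(u\mapsto\sqrt vH(u)+\beta\sqrt{1-v}\sum_{j<k}\sqrt{s_{j+1}-s_j}\,G_j\cdot u\Bigr),\qquad\Theta_j=\frac1{z_j}\log\E_{G_j}e^{z_j\Theta_{j+1}},
\]
and
\[
\Upsilon(v)=N^{-1}\E\Theta_0-(1-v)\hb\int_0^\ell sz\dd s .
\]

Given $H$, the \emph{tilted measure} draws $G_0,\dots,G_{k-1}$ in turn, with densities $e^{z_j(\Theta_{j+1}-\Theta_j)}$. It then draws $y$ and $u$ with the weights appearing in $\cL_\gamma$. Regard $y$ and $u$ as levels $k$ and $k+1$ of the recursion, with exponents $z_k$ and $z_{k+1}$. Let $\E_j$ denote expectation over two copies that share the levels below $j$ and are conditionally independent from level $j$ on.

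Write $R=\ip u{u'}$, and let sums over $j$ run from $0$ to $k+1$. Gaussian integration by parts in $H$ contributes
\[
\tfrac{\beta^2}4\,\E\Bigl[\gamma^{-1}\E_0\|u\|^4-\sum_j(z_j-z_{j-1})\E_jR^2\Bigr]
\]
to the derivative of $N^{-1}\E\Theta_0$. Integration by parts in the $G_j$ contributes
\[
-\hb\,\E\Bigl[\gamma^{-1}\ell\,\E_0\|u\|^2-\sum_j(z_j-z_{j-1})s_j\E_jR\Bigr].
\]
Since $\gamma^{-1}\ell^2-\sum_j(z_j-z_{j-1})s_j^2=2\int_0^\ell sz\dd s$, completing the squares gives
\begin{equation}\label{eq:guerra}
\Upsilon'(v)=\tfrac{\beta^2}4\,\E\Bigl[\gamma^{-1}\E_0(\|u\|^2-\ell)^2-\sum_j(z_j-z_{j-1})\E_j(R-s_j)^2\Bigr].
\end{equation}
The first term in the bracket is at most $\gamma$. At $v=0$, the hypothesis bounds $\Theta_k$ by a sum over coordinates, for which the recursion factorizes. Hence $\Upsilon(v)$ is at most \eqref{eq:gbound} for every $v\in[0,1]$. Finally, $N^{-1}\E\cL(H)\le\Upsilon(1)$.
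\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
For $q\in[0,1]\cap N^{-1}\mathbb Z$ let $U_q=\{u\in\G:|\|u\|^2-q|\le1/N\}$. When $U_q$ is nonempty, put
\[
\mathcal J(q,t)=N^{-1}\log\E_B\exp\{N\max_{U_q}F_{B_t}\}-t/2 .
\]

\noindent\textit{Step 1: reduction to one shell.}
It suffices to prove
\begin{equation}\label{eq:shell}
\E\mathcal J(q,t)\le\sP-c_0(t\wedge1)|q-q(t)|^{16}+CN^{-1}\log N .
\end{equation}
Indeed, for typical $A$, concentration then bounds $\mathcal J(q,t)$ for all $q$ and all $t\in[0,N]\cap N^{-1}\mathbb Z$, with an extra error $N^{-1/4}$. Other values of $t$ follow from \eqref{eq:qt}, because $\mathcal J(q,t)+t/2$ is nondecreasing in $t$ by Jensen's inequality. Given $m$ and $y$, round each $m_i$ to the grid in the direction of $y_i$. This lowers $F_y$ by at most $CN^{-1/2}$ and changes $\|m\|^2$ by at most $2/N$. Summing over $q$ and using \eqref{eq:Z} gives the proposition.

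\medskip\noindent\textit{Step 2: a scalar bound.}
For $|\lambda|\le1$ and a one-dimensional Brownian motion $W'$ independent of $X$, define
\[
f(q,x)=\log\E\exp\bigl\{\Phi(q,x+W_t')-\Phi(q,x)-t/2+\lambda(\varphi(q,x+W_t')^2-q)\bigr\}.
\]
The difference $\Phi(q,x)-\log\cosh x$ is bounded, so $f$ is bounded uniformly in $t$. It is also Lipschitz in $(q,x)$ uniformly in $t$, because the exponent is. Strong concavity gives
\[
\max_a\{ax+\Lambda(q,a)+\lambda a^2\}\le\Phi(q,x)+\lambda\varphi(q,x)^2+2\lambda^2 .
\]
On $U_q$, adding $\lambda(\|u\|^2-q)$ to $F$ and replacing $\|u\|^2$ by $q$ in $V$ costs $C/N$. We can therefore apply Lemma~\ref{lem:guerra} with $\ell=q$, $z=\zeta$ and, up to additive constants, $\psi=\Phi(q,\cdot)+f(q,\cdot)$.

Let $D=\psi^\zeta-\Phi$. The process $D(s,X_s)$ has drift $-\hb\zeta D_x^2$ and diffusion coefficient $\beta D_x$. Since $\zeta\le1$, its exponential is a submartingale, so $D(0,0)\le\log\E e^{f(q,X_q)}$. Thus
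\[
\E\mathcal J(q,t)\le\sP+\mathcal E(q,\lambda)+CN^{-1}\log N,\qquad\mathcal E(q,\lambda)=\log\E e^{f(q,X_q)}+2\lambda^2 .
\]

\noindent\textit{Step 3: the case $q\ge q_*$.}
Here $e^{\Phi(q,x+W_t')-\Phi(q,x)-t/2}$ is the density of the Doob transform that continues $X$ for time $t/\beta^2$. Let $d=\Gamma(q+t/\beta^2)-q$. Hoeffding's lemma gives $\mathcal E(q,\lambda)\le\lambda d+\frac{17}8\lambda^2$, which is at most $-d^2/9$ for $\lambda=-d/4$. By \eqref{eq:Delta},
\[
|d|=|\Delta(q+t/\beta^2)-\Delta(q(t)+t/\beta^2)|\ge c|q-q(t)|^2 .
\]
Hence $\min_\lambda\mathcal E(q,\lambda)\le-c|q-q(t)|^4$.

\medskip\noindent\textit{Step 4: the case $q<q_*$.}
Put $e=q_*-q$. Along $X$, started from any point, $\Phi_{xx}+\Phi_x^2$ has drift $\beta^2(1-\zeta)\Phi_{xx}^2$ and equals $1$ at time $1$. Hence $p=1-\Phi_{xx}-\Phi_x^2$ is nonnegative. Because of the atom at $q_*$,
\[
\E\,p(q,X_q)=\int_q^{q_*}(1-\zeta)\dd s\ge ce .
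\]
Let $k(t)$ be the value of $\E\exp f(q,X_q)$ at $\lambda=0$. Then
\[
k'(t)=-\tfrac12\E\bigl[p(q,X_q+W_t')\exp\{\Phi(q,X_q+W_t')-\Phi(q,X_q)-t/2\}\bigr].
\]
So $k$ is nonincreasing, $k(0)=1$ and $k'(0)\le-ce$. Differentiating once more gives $|k''|\le Ck\le C$. Evaluating $k$ at a small multiple of $(t\wedge1)e$ yields
\[
\mathcal E(q,0)\le-c(t\wedge1)e^2 .
\]
On the other hand, $\E|X_q-X_{q_*}|\le C\sqrt e$. The regularity of $f$ and Step~3 at $q_*$ then give
\[
\min_\lambda\mathcal E(q,\lambda)\le-c(q(t)-q_*)^4+C\sqrt e .
\]
For a small constant $c_1$, use the first bound if $e\ge c_1(q(t)-q)^8$ and the second otherwise. This proves \eqref{eq:shell}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bary}]
In case (a), put $p=1$ and $S(\nu)=N^{-1}\Ent\nu$. In case (b), put $p=q_*$ and $S(\nu)=\E_\nu V$. Let $\Omega$ be the set on which $\nu$ is assumed to be supported. Choose $\bar m\in\G\cap(-1,1)^N$ within $1/N$ of $m$ in every coordinate, and let $q=\|\bar m\|^2$. If $q>p$, we are in case (b) and $\E_\nu\|u-m\|^2\le3\kappa$, so the claim follows from \eqref{eq:holder}. Assume from now on that $q\le p$.

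\medskip\noindent\textit{Step 1: a fixed center.}
Treat $\bar m$ as deterministic. Let $I(s)=\int_s^p\zeta$ and $\bar x_i=x(q,\bar m_i)+\beta^2\bar m_iI(q)$, so that $|\bar x_i|\le C\log N$. Define
\[
\cB=\bigl\{u\in\Omega:\bigl|\|u-\bar m\|^2-(p-q)\bigr|\le\kappa^{1/3}\bigr\}
\]
and
\[
Y(\bar m)=\sup_{\nu'}\Bigl\{\E_{\nu'}\bigl[N^{-1}H(u-\bar m)+\ip{\bar x}{u-\bar m}\bigr]+S(\nu')\Bigr\}.
\]
The supremum is over probability measures $\nu'$ on $\cB$ with $\E_{\nu'\otimes\nu'}\ip{u-\bar m}{u'-\bar m}^2\le10\kappa$. Centers for which there is no such measure are discarded.

Without the last constraint, $NY(\bar m)$ becomes a log-partition function in case (a) and a maximum in case (b). Apply Lemma~\ref{lem:guerra} with $U=\cB-\bar m$, $\ell=p-q$, $z=\zeta(q+\cdot)$ and
\[
\psi_i(x)=\Phi(p,x+\bar x_i)-\bar m_i(x+\bar x_i)+C_4,\qquad C_4=C\kappa-\hb\int_p^1s\zeta\dd s .
\]
Substitution into \eqref{eq:pde} shows that
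\[
\psi_i^z(s-q,x)=\Phi\bigl(s,x+\bar x_i-\beta^2\bar m_iI(s)\bigr)-\bar m_i(x+\bar x_i)+\hb\bar m_i^2I(s)+C_4 .
\]
In particular, $\psi_i^z(0,0)=\Lambda(q,\bar m_i)-\hb\bar m_i^2I(q)+C_4$. Since $qI(q)+\int_q^p(s-q)\zeta\dd s=\int_q^ps\zeta\dd s$, we obtain
\[
\E Y(\bar m)\le V(\bar m)+C\kappa^{1/3}\log N .
\]

\noindent\textit{Step 2: all centers.}
Because of the constraint on $\nu'$, $Y(\bar m)$ is a supremum of Gaussian variables of variance at most $C\kappa/N$. There are at most $(3N)^N$ centers. By the Borell--TIS inequality and a union bound, with probability at least $1-e^{-N}$, every center satisfies $Y(\bar m)\le\E Y(\bar m)+C\sqrt{\kappa\log N}$.

\medskip\noindent\textit{Step 3: conclusion.}
We have $\|u-m\|^2=\|u\|^2-\|m\|^2-2\ip{u-m}m$. By \eqref{eq:var} and Chebyshev's inequality, $\nu(\cB^c)\le C\kappa^{1/3}$. By \eqref{eq:var} again, $\nu'=\nu(\cdot\mid\cB)$ is admissible in $Y(\bar m)$.

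Replacing $\nu'$ by $\nu$ increases the expression in braces by at most $C\kappa^{1/3}\log N$. Here we use that the integrand is bounded by $C\log N$, and that $\Ent\nu\le\Ent\nu'+(1+N\nu(\cB^c))\log2$. Finally,
\[
\E_\nu\ip{\bar x}{u-\bar m}=O(N^{-1}\log N),\qquad\E_\nu H(u-\bar m)=\E_\nu H-H(\bar m)+O(1).
\]
Hence $N^{-1}\E_\nu H+S(\nu)\le F(\bar m)+C\kappa^{1/3}\log N$. By \eqref{eq:holder}, $F(\bar m)\le F(m)+CN^{-1/2}$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{APSSS} M. Aizenman, R. Peled, J. Schenker, M. Shamis and S. Sodin. Matrix regularizing effects of Gaussian perturbations. \emph{Commun. Contemp. Math.} 19, 2017.
\bibitem{AL} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model. arXiv:2609.09103.
\bibitem{ABS} S. Arora, B. Barak and D. Steurer. Subexponential algorithms for unique games and related problems. \emph{J. ACM} 62, 2015.
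\bibitem{AC1} A. Auffinger and W.-K. Chen. On properties of Parisi measures. \emph{Probab. Theory Related Fields} 161, 2015.
\bibitem{AC2} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335, 2015.
\bibitem{BDL} J. Blanchet, P. Dupuis and H. Liu. Efficient importance sampling of Brownian motion avoiding Poissonian obstacles for long time. arXiv preprint, October 2026.
\bibitem{Bou} J. Boursier. Large deviations for the maximum of the generalized TAP free energy. arXiv:2607.29330.
\bibitem{CPS} W.-K. Chen, D. Panchenko and E. Subag. Generalized TAP free energy. \emph{Comm. Pure Appl. Math.} 76, 2023.
\bibitem{DHMR} H. Du, B. Huang, S. Mohanty and A. Rajaraman. Sampling from the Sherrington--Kirkpatrick model up to criticality. arXiv:2610.17717.
\bibitem{AMS} A. El Alaoui, A. Montanari and M. Sellke. Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. arXiv:2203.05093.
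\bibitem{Eld} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem{EKZ} R. Eldan, F. Koehler and O. Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. \emph{Probab. Theory Related Fields} 182, 2022.
\bibitem{GK} D. Gamarnik and E. K{\i}z{\i}lda\u g. Computing the partition function of the Sherrington--Kirkpatrick model is hard on average. \emph{Ann. Appl. Probab.} 31, 2021.
\bibitem{Gue} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233, 2003.
\bibitem{HCKO} D. Herman, S. Chakrabarti, J. L. Kim and G. Ozgul. A fully polynomial approximation algorithm for the Sherrington--Kirkpatrick model. arXiv:2611.05446.
\bibitem{HLY} Z. Hou, J. Liu and Y. Yu. Simulated annealing and weak Poincar\'e inequalities with inverse-polynomial accuracy for the Sherrington--Kirkpatrick model. arXiv:2610.09882.
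\bibitem{JSS} D. Jekel, J. S. Sandhu and J. Shi. Potential Hessian ascent: the Sherrington--Kirkpatrick model. \emph{SODA}, 2025.
\bibitem{LSS} H. Lee, J. S. Sandhu and J. Shi. Potential Hessian ascent IV: sampling the Sherrington--Kirkpatrick model at $\beta<1$. arXiv:2609.30590.
\bibitem{LC} J. S. Liu and R. Chen. Sequential Monte Carlo methods for dynamic systems. \emph{J. Amer. Statist. Assoc.} 93, 1998.
\bibitem{Lop} P. Lopatto. Full replica symmetry breaking in the Sherrington--Kirkpatrick model. arXiv:2607.11756.
\bibitem{MV} M. M\'ezard and M. A. Virasoro. The microstructure of ultrametricity. \emph{J. Physique} 46, 1985.
\bibitem{Mon} A. Montanari. Optimization of the Sherrington--Kirkpatrick Hamiltonian. arXiv:1812.10897.
\bibitem{OAIgap} OpenAI. A spectral gap throughout the high-temperature Sherrington--Kirkpatrick phase. Preprint, github.com/openai/math, September 2026.
\bibitem{OAIup} OpenAI. A typical-start upper bound for low-temperature SK Glauber dynamics. Preprint, github.com/openai/math, September 2026.
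\bibitem{OAIlow} OpenAI. Stretched-exponential barriers for typical SK initial states. Preprint, github.com/openai/math, September 2026.
\bibitem{Sel} M. Sellke. Exponentially slow mixing of the low temperature SK model. arXiv:2511.22621.
\bibitem{Sub} E. Subag. Free energy landscapes in spherical spin glasses. \emph{Duke Math. J.} 173, 2024.
\bibitem{Tal} M. Talagrand. The Parisi formula. \emph{Ann. of Math.} 163, 2006.
\end{thebibliography}

\end{document}
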